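\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\ds}{\dot\sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{On the TAP equations and Plefka's condition\\ in orthogonally invariant spin glasses at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
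\maketitle

\begin{abstract}
In 1995, Parisi and Potters proposed TAP equations for Ising spin glasses whose coupling matrix has Haar distributed eigenvectors. Their Onsager term is given by the $R$-transform of the spectrum. For a general spectrum, the equations have so far been proved only at sufficiently high temperature. We prove them at every temperature and external field, without perturbing the Hamiltonian: the Gibbs measure splits into $e^{o(N)}$ pure states, and the magnetization of a typical state asymptotically solves the equations and satisfies Plefka's stability condition. The results extend to bounded spins and to linear regression with a rotationally invariant design. The proof follows the conditional cavity approach of Chen and Tang, with integration by parts on the orthogonal group in place of the independence of the couplings.
\end{abstract}

\section{Introduction}

The equations of Thouless, Anderson, and Palmer (TAP) \cite{TAP} describe the magnetizations of the pure states of the Sherrington-Kirkpatrick (SK) model. Their form depends on the independence of the couplings. Marinari-Parisi-Ritort \cite{MPR} studied models in which the couplings are dependent and only the law of the coupling matrix is invariant under rotations. For these models, Parisi-Potters \cite{PP} resummed the high temperature expansion and predicted a new Onsager correction, determined by the whole spectrum. Opper-Winther \cite{OW} reached the same prediction by a cavity argument, and the resulting equations now underlie a family of inference algorithms \cite{RSF,Maillard}. Fan-Li-Sen \cite{FLS} proved the prediction at sufficiently high temperature. To our knowledge, it has remained open in the glassy phase, for which it was originally made.

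The goal of this paper is to prove the Parisi-Potters equations at all temperatures. For $x\in\R^N$, let $|x|$ be the Euclidean norm and put $\|x\|=|x|/\sqrt N$. Let $D=\mathrm{diag}(d_1,\ldots,d_N)$ and $h\in\R^N$ be deterministic, and let $O$ be Haar distributed on the orthogonal group. The Hamiltonian and the Gibbs measure on $\Sigma_N=\{-1,1\}^N$ are
\begin{equation}\label{ising}
H(\sigma)=\frac12\,\sigma\cdot J\sigma+h\cdot\sigma,\qquad J=O^TDO,\qquad G(\sigma)=\frac{e^{H(\sigma)}}{Z}.
\end{equation}
The inverse temperature is absorbed into $D$ and $h$. We assume throughout that, for some $\kappa<\infty$ and some probability measure $\mu$,
\begin{equation}\label{assume}
\max_i|d_i|\le\kappa,\qquad\|h\|\le\kappa,\qquad\mu_N:=\frac1N\sum_{i=1}^N\delta_{d_i}\Rightarrow\mu,\qquad\max_id_i\to\lambda_+:=\max\supp\mu.
\end{equation}
The constant $\kappa$ is arbitrary, so there is no restriction on the temperature.

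Let $g(\lambda)=\int(\lambda-t)^{-1}\mu(dt)$ for $\lambda>\lambda_+$, and let $g_+=\lim_{\lambda\downarrow\lambda_+}g(\lambda)\in(0,\infty]$. Define $\cR(0)=\int t\,\mu(dt)$ and
\[
\cR(s)=\begin{cases}g^{-1}(s)-1/s,&0<s<g_+,\\ \lambda_+-1/s,&s\ge g_+.\end{cases}
\]
On $[0,g_+)$ this is the $R$-transform of $\mu$. The extension beyond $g_+$ is the one that appears in the spherical integrals of Guionnet-Ma\"ida \cite{GM}. The $R$-transform is analytic near $0$. On $(0,g_+)$ we have $\cR'(s)=s^{-2}+1/g'(g^{-1}(s))$, which lies in $[0,s^{-2}]$ by Jensen's inequality. Hence $\cR$ is nondecreasing and Lipschitz, and $\cR'$ extends continuously from the interior to $[0,g_+\wedge1]$. We always use this extension of $\cR'$.

At low temperature the equations are meant for the magnetization of a pure state. Chen-Tang \cite{CT} take as a pure state a neighborhood of a sample $\alpha\sim G$. Their neighborhood is a ball, and ultrametricity makes the overlap concentrate in it. We take a cylinder instead. Fix $K=K_N\ge1$. Let $\ell_1,\ell_2,\ldots$ be i.i.d.\ uniform sites and let $k$ be uniform on $\{0,\ldots,K-1\}$, all independent of each other and of $(O,\alpha)$. Set
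\begin{equation}\label{state}
S=\{\ell_1,\ldots,\ell_k\},\qquad\Sigma_N^\alpha=\{\sigma:\sigma_i=\alpha_i\text{ for all }i\in S\}.
\end{equation}
Denote by $\la\cdot\ra^\alpha$ the average under $G$ conditioned on $\Sigma_N^\alpha$, and by $\E$ the expectation over $O$, $\alpha$, $k$, and $(\ell_r)$. Given $S$, the sets $\Sigma_N^\alpha$ partition $\Sigma_N$ into at most $2^K$ parts. They are pure as soon as $K\to\infty$: by Lemma \ref{pure} below, the overlap $R_{1,2}=\sigma^1\cdot\sigma^2/N$ of two samples from $\la\cdot\ra^\alpha$ concentrates around $\|\la\sigma\ra^\alpha\|^2$. For $m\in[-1,1]^N$, define
\[
\Delta(m)=\Bigl\|m-\tanh\bigl(h+Jm-\cR(1-\|m\|^2)\,m\bigr)\Bigr\|,
\]
where $\tanh$ acts coordinatewise. The Parisi-Potters equations are $\Delta(m)=0$.

\begin{theorem}[TAP equations]\label{thm:tap}
If $K\to\infty$ and $K/N\to0$, then
\[
\lim_{N\to\infty}\E\,\Delta\bigl(\la\sigma\ra^\alpha\bigr)^2=0.
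\]
\end{theorem}

The TAP equations come with a stability criterion, found by Plefka \cite{Plefka} for the SK model. Its predicted form in the present setting involves $\cR'$, see \cite{OW,CO}. We prove it when $K/N$ tends to zero slowly.

\begin{theorem}[Plefka's condition]\label{thm:plefka}
There is a sequence $\epsilon_N\to0$ with $\epsilon_NN\to\infty$ such that the following holds whenever $\epsilon_NN\le K\le N/4$. With $m=\la\sigma\ra^\alpha$ and $q=\|m\|^2$,
\[
\lim_{N\to\infty}\E(1-q-g_+)_+=0,\qquad
\lim_{N\to\infty}\E\Bigl(\cR'\bigl((1-q)\wedge g_+\bigr)\,\frac1N\sum_{i=1}^N(1-m_i^2)^2-1\Bigr)_+=0.
\]
\end{theorem}

Both theorems apply to $K=\lceil\epsilon_NN\rceil$. For this choice, the first limit in Theorem \ref{thm:plefka} says that the Onsager term is given by the $R$-transform itself, and the extension beyond $g_+$ is not needed. Two examples are the following. In the random orthogonal model of \cite{MPR,PP}, $\mu=(\delta_\beta+\delta_{-\beta})/2$, $g_+=\infty$, and
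\[
\cR(s)=\frac{\sqrt{1+4\beta^2s^2}-1}{2s}.
\]
In the Hopfield model with $M\sim\varrho N$ Gaussian patterns, $J=\beta\,\Xi^T\Xi/N$ for an $M\times N$ standard Gaussian matrix $\Xi$. The theorems apply after conditioning on the spectrum, and $\cR(s)=\varrho\beta/(1-\beta s)$ for $s<g_+$.

The TAP equations do not depend on the particular construction \eqref{state}. For $A\subseteq\Sigma_N$, let $m^A$ be the mean of $G$ conditioned on $A$. We write $o_P(1)$ for a term that tends to zero in probability.

\begin{theorem}[Other pure states]\label{thm:sets}
Let $A=A_N\subseteq\Sigma_N$ and $q_N\in[0,1]$ be random, possibly depending on $O$. Assume that $1/G(A)$ is tight and that, for every $\epsilon>0$,
\[
G^{\otimes2}\bigl(\sigma^1,\sigma^2\in A,\ R_{1,2}>q_N+\epsilon\bigr)=o_P(1).
\]
Then, for a constant $C=C(\kappa,\mu)$,
\[
\Delta(m^A)\le C\bigl(q_N-\|m^A\|^2\bigr)_+^{1/2}+o_P(1).
\]
\end{theorem}

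Thus every set of non-negligible weight on which the overlap concentrates gives an asymptotic solution. Taking $A=\Sigma_N$ shows that the full Gibbs mean solves the equations wherever the overlap concentrates, with no smallness condition on $D$. The theorem also applies to the balls $A=\{\sigma:\sigma\cdot\alpha/N>q_*-\epsilon\}$ of \cite{CT}. If the overlap is asymptotically ultrametric and at most $q_*$, and these balls have non-negligible weight, then $\Delta(m^A)\le C\sqrt\epsilon+o_P(1)$.

As in \cite{FLS,CT}, the equations are obtained in mean square over the sites. We do not prove ultrametricity, the TAP formula for the free energy, or the convergence of an iterative scheme.

\subsection{Related works}

{\bf Independent Couplings.} At high temperature, the TAP equations of the SK model are due to Talagrand \cite{Tal} and Chatterjee \cite{Chatterjee}. For generic mixed $p$-spin models at low temperature, Auffinger-Jagannath \cite{AJ} and Chen-Tang \cite{CT} proved equations for the pure states using Panchenko's ultrametricity theorem \cite{Pan}. Chen-Panchenko-Subag \cite{CPS} studied the TAP equations and Plefka's condition through a generalized TAP free energy. Aronow-Lopatto \cite{AL} recently identified the overlap structure of mixed even $p$-spin models without a genericity assumption. All of these works concern independent Gaussian couplings.

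\smallskip
{\noindent\bf Orthogonally Invariant Couplings.} The free energy at high temperature was computed by Bhattacharya-Sen \cite{BS} in zero field and by Fan-Wu \cite{FW} with a field. A recent preprint \cite{OAI} gives a variational formula at all temperatures; we do not use it. TAP variational formulas for two-spin models with a general interaction matrix are studied in \cite{BBF}. The results closest to ours are those of Fan-Li-Sen \cite{FLS} and, for linear regression, Li-Fan-Sen-Wu \cite{LFSW}. They prove the TAP equations under a high temperature condition, by showing that a message passing algorithm converges to the Gibbs mean. Our theorems remove the condition on the temperature.

\smallskip
{\noindent\bf Pinning and Stein's Method.} The fact that revealing a few spins decorrelates the others is the pinning lemma of Montanari \cite{Mon} and Raghavendra-Tan \cite{RT}, see also \cite{CKPZ}. Coja-Oghlan and Perkins \cite{CP} used it to decompose Gibbs measures on sparse graphs into states that solve the belief propagation equations. The use of a Stein identity for the local field comes from \cite{Chatterjee}. Integration by parts for the Haar measure is the source of the Schwinger-Dyson equations of random matrix theory, see, e.g., \cite{CGM}. The idea of first expressing the Onsager term through the covariance of the spins is taken from \cite{OW}.

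\subsection{Further results for general spins and linear regression}

Our proofs apply to a larger class of models. Let $P$ be a probability measure on $[-1,1]$ that is not a point mass, and let $a,v\in\R^N$ be deterministic with $\|a\|,\|v\|\le\kappa$. With $b=O^Tv$, define
\begin{equation}\label{general}
H(\sigma)=\frac12(\sigma-a)\cdot J(\sigma-a)+b\cdot(\sigma-a)+h\cdot\sigma,\qquad G(d\sigma)\propto e^{H(\sigma)}P^{\otimes N}(d\sigma).
\end{equation}
The state $\la\cdot\ra^\alpha$ is obtained by fixing $\sigma_S=\alpha_S$ and giving the other spins the density proportional to $e^H$. Let $m$ and $\Gamma$ be its mean and covariance matrix, and put
\begin{equation}\label{theta}
\chi=\frac1N\tr\Gamma,\qquad V=\cR(\chi),\qquad\theta=J(m-a)+b-Vm.
\end{equation}
For $r,w\in\R$, let $p_{r,w}$ be the probability measure proportional to $e^{rs+ws^2/2}P(ds)$.

\begin{theorem}\label{thm:general}
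Assume \eqref{assume}, $K\to\infty$, and $K\le N/4$.
\begin{itemize}
\item[(i)] For every continuous $\varphi:[-1,1]\to\R$,
\[
\lim_{N\to\infty}\E\,\frac1N\sum_{i\notin S}\Bigl|\la\varphi(\sigma_i)\ra^\alpha-\int\varphi\,dp_{h_i+\theta_i,V}\Bigr|=0.
\]
\item[(ii)] If $\liminf K/N>0$, then
\[
\lim_{N\to\infty}\E(\chi-g_+)_+=0,\qquad\lim_{N\to\infty}\E\Bigl(\cR'(\chi\wedge g_+)\,\frac1N\sum_{i=1}^N\Gamma_{ii}^2-1\Bigr)_+=0.
\]
\end{itemize}
\end{theorem}

Taking $\varphi(s)=s$ and $\varphi(s)=s^2$ in (i) gives a closed system for $(m,\chi)$ when $K=o(N)$. As an application, consider observations $Y=Xa+w$ with design $X=\Lambda O$, where $\Lambda$, $a$, and $w$ are independent of $O$. The posterior for the prior $P^{\otimes N}$ and the assumed noise variance $\varsigma$ has the form \eqref{general}, with
\[
J=-X^TX/\varsigma,\qquad b=X^Tw/\varsigma,\qquad h=0,\qquad\theta=X^T(Y-Xm)/\varsigma-Vm.
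\]
Provided that the above bounds and \eqref{assume} hold conditionally on $(\Lambda,a,w)$, we obtain the TAP equations predicted in \cite{OW,Maillard} for its pure states. This holds at every noise level, and neither the prior nor the noise has to be correctly specified.

\subsection{Organization of the paper}

Section \ref{sec:sketch} fixes the notation and outlines the argument. Section \ref{sec:onsager} identifies the Onsager coefficient. In Section \ref{sec:clt} we prove a central limit theorem for the local field in a pure state and deduce the TAP equations. Section \ref{sec:plefka} establishes Plefka's condition by comparing two nested states. Theorem \ref{thm:sets} is proved in the appendix.

\section{Proof Sketch}\label{sec:sketch}

\subsection{Notations}

\begin{notation}
Until the appendix, we work with the model \eqref{general}. Sections \ref{sec:onsager} and \ref{sec:clt} allow a slightly more general pinned set,
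\[
S=\{\ell_1,\ldots,\ell_{n+k}\},\qquad K\to\infty,\qquad n+K\le N/2,
\]
where $n=n_N\ge0$ is deterministic. The constants $C,c>0$ depend only on $\kappa$, $\mu$, $P$, and the test functions under consideration.
\end{notation}

\begin{notation}
We abbreviate $\la\cdot\ra^\alpha$ to $\la\cdot\ra$, and $\Cov$ refers to this measure. The average of $F$ under the full Gibbs measure is $G(F)$. A quantity is \emph{determined by the state} if it is a function of $O$, $k$, $(\ell_r)$, and $\alpha_S$. Since $\sigma_S=\alpha_S$ in the state, such a quantity can also be regarded as a function of $(O,\sigma)$, for fixed $k$ and $(\ell_r)$. Resampling from a conditional law preserves the joint law, so
\begin{equation}\label{resample}
\E\la F(O,\sigma)\ra=\E F(O,\alpha)=\E\,G(F).
\end{equation}
\end{notation}

\begin{notation}
We write
\[
x=\sigma-a,\qquad y=Jx+b,\qquad\ds=\sigma-m.
\]
The norms $\|x\|$, $\|y\|$, and $\|\ds\|$ are at most $C$ for every $\sigma\in[-1,1]^N$. Primes denote the same vectors for an independent replica $\sigma'$, and $\la\cdot\ra'$ averages over $\sigma'$ drawn from the state. Note that $\theta=\la y\ra-Vm$.
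\end{notation}

\subsection{Proof sketch of Theorem \ref{thm:tap}}

{\bf Step 1: Concentration in a pure state.} The covariance matrix of the state has operator norm $o(N)$. Therefore $\ds$ is almost orthogonal to every vector that does not depend on $\sigma$. This fact controls the error terms in the next two steps.

\medskip
{\noindent\bf Step 2: The Onsager coefficient.} Let $\nu$ be the spectral measure of $J$ in the direction $\ds/\sqrt N$. Invariance under all infinitesimal rotations gives $(\lambda-t)\nu(dt)\approx\mu(dt)$ for some number $\lambda$. The total mass of $\nu$ is close to $\chi$. This determines $\lambda$ and yields
\[
N^{-1}\ds\cdot J\ds\approx\chi\cR(\chi).
\]

{\noindent\bf Step 3: Central limit theorem for the local field.} We next use only the rotations that move the $i$-th coordinate axis. Together with Step 2, they give the Stein identity
\[
\Cov(f,\,y_i-V\sigma_i)\approx(V-J_{ii})\la\partial_yf\ra,\qquad f=f(\sigma_i,y_i).
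\]
Thus $y_i-\theta_i-V\sigma_i$ is approximately Gaussian and independent of $\sigma_i$. The law of $\sigma_i$ given the other spins is known exactly. These two facts are compatible only if $\sigma_i$ has the law $p_{h_i+\theta_i,V}$, which is the TAP equation.

\subsection{Cavity method: A comparison}

The plan above is that of \cite{CT}: condition on a neighborhood of a Gibbs sample, use the concentration of the overlap there to prove a central limit theorem for the field at one site, and read off the Onsager term. In \cite{CT}, the Gaussian law comes from the couplings of the cavity spin, which are independent of the remaining system. Their covariance also gives the Onsager coefficient explicitly. Here a row of $J$ is not independent of the other rows, and the coefficient is not known in advance. We therefore rotate the cavity site instead of deleting it, and we compute the coefficient separately in Step 2. The dependence of $\alpha$ on the disorder, treated in \cite{CT} by a change of measure, enters here as one more term in the integration by parts.

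\section{The Onsager coefficient}\label{sec:onsager}

\subsection{Concentration of the overlap}

Let $\widetilde\Gamma$ be the covariance matrix of $(\sigma_i^2)_{i\le N}$ in the state, and define $\iota\ge0$ by
\[
\iota^4=N^{-2}\bigl(\|\Gamma\|_{\HS}^2+\|\widetilde\Gamma\|_{\HS}^2\bigr)\le2.
\]
The first assertion below is the pinning lemma \cite{Mon,RT}. We include its short proof.

\begin{lemma}\label{pure}
We have $\E\|\Gamma\|_{\HS}^2\le N^2/K$ and $\E\iota^4\le2/K$. If $u\in\R^N$ and $c_1,\ldots,c_N\in[-1,1]$ do not depend on $\sigma$, and $F$ is a real function, then
\begin{align}
\la(u\cdot\ds)^2\ra&\le\iota^2N|u|^2,\qquad|\la F\ds\ra|\le\iota\sqrt N\la F^2\ra^{1/2},\label{linear}\\
\Bigl\la\Bigl(\frac1N\sum_ic_i(\ds_i^2-\Gamma_{ii})\Bigr)^2\Bigr\ra&\le C\iota^2.\label{square}
\end{align}
Moreover, $\la(R_{1,2}-\|m\|^2)^2\ra\le C\iota^2$ and $c\le\chi\le1$.
\end{lemma}

\begin{proof}
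Let $m^{(r)}$ and $\Gamma^{(r)}$ be the mean and covariance when $\ell_1,\ldots,\ell_r$ are pinned. The sequence $(m^{(r)})$ is a martingale. Under any law on $[-1,1]^N$, the Cauchy-Schwarz inequality shows that the variance of the conditional mean of $\sigma_i$ given $\sigma_j$ is at least the squared covariance of $\sigma_i$ and $\sigma_j$. Averaging over $j=\ell_{r+1}$ gives
\[
\E\|m^{(r+1)}\|^2-\E\|m^{(r)}\|^2=\E\|m^{(r+1)}-m^{(r)}\|^2\ge N^{-2}\E\|\Gamma^{(r)}\|_{\HS}^2.
\]
Sum over $n\le r<n+K$ to get the first bound. The same argument applies to $(\sigma_i^2)$ and gives the second.

Both covariance matrices have operator norm at most $\iota^2N$. This proves the first inequality in \eqref{linear}, and the second follows by duality. For \eqref{square}, use $\ds_i^2-\Gamma_{ii}=\sigma_i^2-\la\sigma_i^2\ra-2m_i\ds_i$. The variance of the overlap equals $N^{-2}(\|\Gamma\|_{\HS}^2+2m\cdot\Gamma m)\le C\iota^2$.

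Finally, $z_i=y_i-J_{ii}\sigma_i$ does not depend on $\sigma_i$, and
\begin{equation}\label{callen}
\text{for $i\notin S$, the law of $\sigma_i$ given the other spins is }p_{h_i+z_i,J_{ii}}.
\end{equation}
For every $\sigma$ we have $\|h+z\|\le C$. Since $|S|\le N/2$, at least $N/4$ sites outside $S$ satisfy $|h_i+z_i|\le2C$. At those sites the law \eqref{callen} has variance bounded below. As $\Gamma_{ii}$ is at least the average conditional variance, $\chi\ge c$.
\end{proof}

\subsection{Integration by parts on the orthogonal group}

For an antisymmetric matrix $A$, let $L_AF(O,\sigma)=\frac d{dt}F(Oe^{-tA},\sigma)|_{t=0}$. This expression is linear in $A$. Write $L_{ij}$ for the case $A=e_ie_j^T-e_je_i^T$, so that $L_{ii}=0$. Since $J$ moves to $e^{tA}Je^{-tA}$ and $b$ moves to $e^{tA}b$,
\begin{equation}\label{deriv}
L_A\varphi(J)=A\varphi(J)-\varphi(J)A,\qquad L_AH=x\cdot Ay,\qquad L_Ay=Ay-JAx.
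\end{equation}
The pinned spins are held fixed when we differentiate, so
\begin{equation}\label{gibbsderiv}
L_A\la F\ra=\la L_AF\ra+\Cov(F,L_AH),\qquad L_A\ds=-\la\ds'\,(x'\cdot Ay')\ra'.
\end{equation}

\begin{lemma}\label{ibp}
If $F(O,\sigma)$ and its first derivatives in $O$ are bounded, and $F$ is smooth in $O$, then
\[
\E\bigl\la L_AF+F\bigl(L_AH-G(L_AH)\bigr)\bigr\ra=0.
\]
\end{lemma}

\begin{proof}
Condition on $k$ and $(\ell_r)$. By invariance of the Haar measure, $\E\,L_AG(F)=0$. Now
\[
L_AG(F)=G\bigl(L_AF+F(L_AH-G(L_AH))\bigr),
\]
and \eqref{resample} completes the proof.
\end{proof}

\subsection{The spectral measure of the thermal fluctuation}

Define a nonnegative measure $\nu$ on the spectrum of $D$, depending on $(O,\sigma)$, by
\[
\nu(\varphi)=N^{-1}\ds\cdot\varphi(J)\ds.
\]
Put $\nu_0=\|\ds\|^2\le4$ and $\nu_1=N^{-1}\ds\cdot J\ds$. From \eqref{deriv} and \eqref{gibbsderiv},
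\begin{equation}\label{nuderiv}
L_A\nu(\varphi)=\frac2N\Bigl(\ds\cdot A\varphi(J)\ds-\bigl\la(\ds'\cdot\varphi(J)\ds)(x'\cdot Ay')\bigr\ra'\Bigr).
\end{equation}

\begin{lemma}\label{ward}
For a polynomial $\varphi$, let
\[
W=\int(1+\nu_1-\nu_0t)\varphi(t)\,\nu(dt)-\nu_0\int\varphi\,d\mu_N.
\]
Then $\E\la W^2\ra\le C(\E\iota+N^{-1})$.
\end{lemma}

\begin{proof}
Let $B=\varphi(J)$ and $u=B\ds$. Note that $|W|\le C$. Apply Lemma \ref{ibp} with $L_{ij}$ and $F=Wu_i\ds_j$, and sum over all $i,j$. There are five contributions. Below, an \emph{error} is a term whose absolute value has $\la\cdot\ra$-average at most $C(\iota N^2+N)$.

\smallskip
{\noindent\bf The Hamiltonian.} We have
\[
\sum_{i,j}u_i\ds_jL_{ij}H=(u\cdot x)(\ds\cdot y)-(\ds\cdot x)(u\cdot y).
\]
Insert $x=\ds+\la x\ra$ and $y=J\ds+\la y\ra$. By \eqref{linear}, each term containing $\la x\ra$ or $\la y\ra$ is an error. What remains is $N^2\bigl(\nu(\varphi)\nu_1-\nu_0\,\nu(t\varphi)\bigr)$.

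\smallskip
{\noindent\bf The normalization.} The sum $\sum_{i,j}u_i\ds_jG(L_{ij}H)$ is the average over $\sigma'\sim G$ of
\[
(u\cdot x')(\ds\cdot y')-(\ds\cdot x')(u\cdot y').
\]
For fixed $\sigma'$, this is an error by \eqref{linear}.

\smallskip
{\noindent\bf The derivative of $B$.} By \eqref{deriv}, $((L_{ij}B)\ds)_i=u_j-\one_{i=j}u_i-B_{ii}\ds_j+B_{ij}\ds_i$. Multiplying by $\ds_j$ and summing gives exactly
\[
N\,u\cdot\ds-|\ds|^2\tr B=N^2\Bigl(\nu(\varphi)-\nu_0\int\varphi\,d\mu_N\Bigr).
\]

{\noindent\bf The derivative of $\ds$.} By \eqref{gibbsderiv}, the sum $\sum_{i,j}\bigl((BL_{ij}\ds)_i\ds_j+u_iL_{ij}\ds_j\bigr)$ equals
\[
-\bigl\la(B\ds'\cdot x')(\ds\cdot y')-(B\ds'\cdot y')(\ds\cdot x')+(\ds'\cdot y')(u\cdot x')-(\ds'\cdot x')(u\cdot y')\bigr\ra'.
\]
Each product contains the inner product of $\ds$ with a vector independent of $\sigma$, so this is an error.

\smallskip
{\noindent\bf The derivative of $W$.} The function $W$ is a polynomial in the bounded quantities $\nu(\psi)$, where $\psi\in\{1,t,\varphi,t\varphi\}$. The sum $\sum_{i,j}u_i\ds_jL_{ij}\nu(\psi)$ is the right-hand side of \eqref{nuderiv} evaluated at $A=u\ds^T-\ds u^T$. This matrix has operator norm at most $CN$. The sum is therefore bounded by $CN+CN\la|\ds'\cdot\psi(J)\ds|\ra'$, and it is an error by \eqref{linear}.

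\smallskip
The first four contributions are multiplied by $W$, and their two main terms add up to $N^2W$. Hence $N^2\E\la W^2\ra\le C(N^2\E\iota+N)$.
\end{proof}

\begin{prop}\label{onsager}
We have $\E\la(\nu_1-\chi V)^2\ra\to0$. If $\liminf K/N>0$, then also $\E(\chi-g_+)_+\to0$.
\end{prop}

\begin{proof}
Under $\E\la\cdot\ra$, the measure $\nu$ is a random element of the compact space of measures on $[-\kappa,\kappa]$ with mass at most $4$. Pass to any subsequence along which it converges in law, and keep the same notation for the limit. By \eqref{square} and Lemma \ref{pure}, $\nu_0-\chi\to0$ in probability and the limit has $\nu_0\ge c$. By \eqref{assume}, the limit is supported in $[-\kappa,\lambda_+]$. Lemma \ref{ward}, applied to all monomials, shows that almost surely
\begin{equation}\label{resolvent}
(\lambda-t)\,\nu(dt)=\mu(dt),\qquad\text{where }\lambda=\frac{1+\nu_1}{\nu_0}.
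\end{equation}
Both measures are nonnegative, so $\lambda\ge\lambda_+$ and $\mu(\{\lambda\})=0$. Consequently,
\begin{equation}\label{mass}
\nu_0=\int\frac{\mu(dt)}{\lambda-t}+\nu(\{\lambda\}).
\end{equation}
If $\lambda>\lambda_+$, the last term vanishes and $\nu_0=g(\lambda)<g_+$. If $\lambda=\lambda_+$, then $\nu_0\ge g_+$. In both cases $\lambda-1/\nu_0=\cR(\nu_0)$, that is, $\nu_1=\nu_0\cR(\nu_0)$. Since $\cR$ is continuous and all quantities are bounded, the first assertion follows.

For the second, we may assume that $g_+<\infty$ and $K\ge\epsilon N$ for some $\epsilon>0$. Then $\mu(\{\lambda_+\})=0$. Let $\Pi$ be the spectral projection of $J$ on $(\lambda_+-r,\infty)$, where $r>0$. Before taking the limit,
\[
\E\bigl\la\nu((\lambda_+-r,\infty))\bigr\ra=\frac{\E\tr(\Pi\Gamma)}N\le\frac{\sqrt{\tr\Pi}\;\E\|\Gamma\|_{\HS}}N\le\Bigl(\frac{\mu_N((\lambda_+-r,\infty))}\epsilon\Bigr)^{1/2}.
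\]
Let $N\to\infty$ and then $r\downarrow0$. The limit measure almost surely has no atom at $\lambda_+$, so \eqref{mass} gives $\nu_0\le g_+$.
\end{proof}

Write $\bar\nu_1=\la\nu_1\ra$ and
\[
\rho=\Bigl\la\Bigl(\frac{\ds\cdot y}N-\bar\nu_1\Bigr)^2+\Bigl(\frac{\ds\cdot x}N-\chi\Bigr)^2\Bigr\ra^{1/2}.
\]
Since $\ds\cdot y=N\nu_1+\ds\cdot\la y\ra$ and $\ds\cdot x=N\nu_0+\ds\cdot\la x\ra$, Lemma \ref{pure} and Proposition \ref{onsager} imply
\begin{equation}\label{rho}
\E\rho\to0,\qquad\E|\bar\nu_1-\chi V|\to0.
\end{equation}

\section{From the local field to the TAP equations}\label{sec:clt}

Let $\nabla_iF$ be the vector $(L_{ij}F)_{j\le N}$. By \eqref{deriv},
\begin{equation}\label{grad}
\nabla_iH=x_iy-y_ix,\qquad\nabla_iy_i=y-y_ie_i-J_{ii}x+x_iJe_i.
\end{equation}
For use in Section \ref{sec:plefka}, we carry one additional variable through the argument. Call $\zeta=\zeta(O,\sigma)\in[0,1]$ \emph{slow} if it is smooth in $O$, with bounded derivatives for each $N$, and
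\[
\vartheta:=\frac1N\Bigl(\sum_i\la|\nabla_i\zeta|^2\ra\Bigr)^{1/2}\quad\text{satisfies}\quad\vartheta\le C,\quad\E\vartheta\to0.
\]
It may also depend on $k$ and $(\ell_r)$. For the TAP equations it is enough to take $\zeta=0$.

\subsection{A Stein identity}

\begin{lemma}\label{stein}
Let $\zeta$ be slow. Let $f:[-1,1]\times\R\times[0,1]\to\R$ be smooth and bounded, with bounded derivatives of the first two orders. Write $f=f(\sigma_i,y_i,\zeta)$ and
\[
T_i=(\bar\nu_1-J_{ii}\chi)\la\partial_yf\ra+\bar\nu_1\Cov(f,\sigma_i)-\chi\Cov(f,y_i).
\]
Then $N^{-1}\sum_i\E\,T_i\tanh T_i\to0$.
\end{lemma}

\begin{proof}
Define
\[
Y_i^2=1+\la x_i^2+y_i^2\ra+G(x_i^2+y_i^2)+N^{-1}\la|\nabla_i\zeta|^2\ra.
\]
Then $N^{-1}\sum_iY_i^2\le C$ holds deterministically. By \eqref{grad},
\[
|\nabla_iy_i|\le C\sqrt N,\qquad\la|\nabla_iH|^2\ra^{1/2}+|G(\nabla_iH)|\le C\sqrt N\,Y_i.
\]
We first bound the gradient of $T_i$. By \eqref{gibbsderiv},
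\[
|\nabla_i\la F\ra|\le\la|\nabla_iF|\ra+C\sqrt N\,Y_i\la F^2\ra^{1/2}.
\]
For the bounded functions $F=f,\partial_yf,\sigma_i,f\sigma_i,\nu_0,\nu_1$, this is at most $C\sqrt N\,Y_i$; for the last two we use \eqref{nuderiv}. For $F=y_i$ and $F=fy_i$, we have $|\la F\ra|\le CY_i$ and $|\nabla_i\la F\ra|\le C\sqrt N\,Y_i^2$. Also $|\nabla_iJ_{ii}|\le C$. The product rule shows that $\Psi=\tanh T_i$ satisfies
\begin{equation}\label{psigrad}
|\nabla_i\Psi|\le C\sqrt N\,Y_i^2.
\end{equation}

Apply Lemma \ref{ibp} with $L_{ij}$ and $F=\Psi f\ds_j/N$, and sum over $j$. Since $\Psi$ is determined by the state, we get
\[
\E\bigl[\Psi\,(\mathrm{I}+\mathrm{II}+\mathrm{III})+\mathrm{IV}\bigr]=0,
\]
where
\begin{align*}
\mathrm I&=\frac1N\la\partial_yf\;\ds\cdot\nabla_iy_i\ra,\\
\mathrm{II}&=\frac1N\la f\,\ds\cdot\nabla_iH\ra+\frac{\la f\ra}N\sum_jL_{ij}\ds_j=\frac1N\Cov(f,\ds\cdot\nabla_iH),\\
\mathrm{III}&=\frac1N\la\partial_\zeta f\;\ds\cdot\nabla_i\zeta\ra-\frac1N\la f\ds\ra\cdot G(\nabla_iH),\\
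\mathrm{IV}&=\frac1N\la f\ds\ra\cdot\nabla_i\Psi.
\end{align*}
The second expression for $\mathrm{II}$ uses \eqref{gibbsderiv}. From \eqref{grad},
\begin{align*}
\ds\cdot\nabla_iy_i&=\ds\cdot y-J_{ii}\,\ds\cdot x-y_i\ds_i+x_i(J\ds)_i,\\
\ds\cdot\nabla_iH&=x_i\,(\ds\cdot y)-y_i\,(\ds\cdot x).
\end{align*}
Replace $\ds\cdot y/N$ by $\bar\nu_1$ and $\ds\cdot x/N$ by $\chi$. Since $x_i-\sigma_i$ is constant and $|(J\ds)_i|\le C\sqrt N$,
\[
|\mathrm I+\mathrm{II}-T_i|\le C(\rho+N^{-1/2})Y_i.
\]
By \eqref{linear} and \eqref{psigrad},
\[
|\mathrm{III}|+|\mathrm{IV}|\le CN^{-1/2}\la|\nabla_i\zeta|^2\ra^{1/2}+C\iota Y_i^2.
\]
Averaging over $i$ gives
\[
\frac1N\sum_i\E\,T_i\tanh T_i\le C\,\E(\rho+\vartheta+\iota+N^{-1/2}),
\]
which tends to zero by \eqref{rho} and Lemma \ref{pure}.
\end{proof}

\subsection{Central limit theorem for the local field}

Let $I$ be a uniform site, independent of everything else. From now on $\E$ includes the average over $I$. Define
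\[
\xi_i=y_i-\theta_i-V\sigma_i.
\]

\begin{theorem}[Central limit theorem]\label{clt}
Let $\zeta$ be slow. Let $r_1,\ldots,r_N\in\R^d$ be determined by the state, with $d$ fixed and $r_I$ tight. Then $(V-J_{II})_-\to0$ in probability and, for every bounded continuous $\Phi$,
\[
\lim_{N\to\infty}\E\Bigl|\bigl\la\Phi(\sigma_I,\xi_I,\zeta,r_I)\bigr\ra-\bigl\la\E_Z\Phi\bigl(\sigma_I,Z\sqrt{(V-J_{II})_+},\zeta,r_I\bigr)\bigr\ra\Bigr|=0,
\]
where $Z$ is an independent standard Gaussian variable.
\end{theorem}

\begin{proof}
Let $\pi$ be the law of $(\sigma_I,y_I,\zeta)$ in the state. We have $\E\la y_I^2\ra\le C$. Sets of laws with a bounded second moment are compact in the $1$-Wasserstein distance, so
\begin{equation}\label{tuple}
(\pi,\ J_{II},\ h_I,\ \chi,\ \bar\nu_1,\ r_I,\ \one_{I\notin S})
\end{equation}
is tight when $\pi$ is given this topology. Pass to any subsequence along which \eqref{tuple} converges in law. Denote the limits of $J_{II}$ and $h_I$ by $J_*$ and $h_*$, and write $(\sigma,y,\zeta)$ for the coordinates under the limit $\pi$. In the limit, $\chi\ge c$ and $\bar\nu_1=\chi V$ by \eqref{rho}, where $V=\cR(\chi)$.

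The quantities $T_I$ and $\theta_I$ are continuous functions of \eqref{tuple}. The limit of the latter is $\theta=\pi(y)-V\pi(\sigma)$. Put $\xi=y-\theta-V\sigma$, so that $\pi(\xi)=0$. Apply Lemma \ref{stein} to the real and imaginary parts of $f=\varphi(\sigma,\zeta)e^{\ii ty}$, for rational $t$ and polynomials $\varphi$ with rational coefficients. Dividing by $\chi$, we find that almost surely
\begin{equation}\label{steinlimit}
\pi(f\xi)=(V-J_*)\,\pi(\partial_yf)
\end{equation}
for all these $f$. As $y$ is $\pi$-integrable, \eqref{steinlimit} extends to all real $t$ and all continuous complex $\varphi$. In particular, it holds for $f=\varphi(\sigma,\zeta)e^{\ii t\xi}$. Hence $\psi(t)=\pi(\varphi\,e^{\ii t\xi})$ solves $\psi'(t)=-t(V-J_*)\psi(t)$, and
\[
\pi\bigl(\varphi\,e^{\ii t\xi}\bigr)=\pi(\varphi)\,e^{-(V-J_*)t^2/2}.
\]
Taking $\varphi=1$ shows that $V\ge J_*$. We conclude that, almost surely,
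\begin{equation}\label{gauss}
\text{under $\pi$, the variable $\xi$ is $N(0,V-J_*)$ and is independent of $(\sigma,\zeta)$.}
\end{equation}
The absolute difference in the statement is a bounded continuous function of \eqref{tuple}, and by \eqref{gauss} it vanishes at every subsequential limit. This proves the theorem.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:general}(i) and \ref{thm:tap}}

Take $n=0$ and $\zeta=0$, and consider a subsequential limit of \eqref{tuple}. Work on the event that its last coordinate equals $1$. Put $z=y-J_*\sigma$. Property \eqref{callen} passes to the limit, because it is expressed by the identities
\[
\pi\bigl(\psi(z)\varphi(\sigma)\bigr)=\pi\Bigl(\psi(z)\int\varphi\,dp_{h_*+z,J_*}\Bigr)
\]
for bounded continuous $\psi$ and $\varphi$, and both sides are continuous in $(\pi,h_*,J_*)$. Thus the law of $(\sigma,z)$ has the form
\[
e^{(h_*+z)\sigma+J_*\sigma^2/2}\,P(d\sigma)\,\omega(dz)
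\]
for some measure $\omega$. For continuous $\varphi\ge0$, it follows that
\[
\pi\bigl(\varphi(\sigma)e^{-z\sigma}\bigr)=\omega(\R)\int\varphi(s)\,e^{h_*s+J_*s^2/2}\,P(ds).
\]
On the other hand, $z=\theta+(V-J_*)\sigma+\xi$, so \eqref{gauss} gives
\[
\pi\bigl(\varphi(\sigma)e^{-z\sigma}\bigr)=\pi\bigl(\varphi(\sigma)\,e^{-\theta\sigma-(V-J_*)\sigma^2/2}\bigr).
\]
Comparing the two formulas shows that $\omega(\R)$ is finite and that the law of $\sigma$ under $\pi$ is $p_{h_*+\theta,V}$. The quantity
\[
\one_{I\notin S}\Bigl|\la\varphi(\sigma_I)\ra-\int\varphi\,dp_{h_I+\theta_I,V}\Bigr|
\]
is a bounded continuous function of \eqref{tuple} that vanishes at every subsequential limit. This proves Theorem \ref{thm:general}(i).

For the model \eqref{ising}, take $a=v=0$ and $P$ uniform on $\{-1,1\}$. Then $\chi=1-\|m\|^2$, $\theta=Jm-Vm$, and $p_{r,w}$ has mean $\tanh r$. The sites in $S$ contribute at most $4K/N$ to $\Delta(m)^2$, and each other coordinate of the residual is bounded by $2$. Theorem \ref{thm:tap} follows. \qed

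\section{Plefka's condition}\label{sec:plefka}

We now pin a few more spins. The field $\theta_i$ then changes as if $\sigma_i$ had been observed through a weak Gaussian channel. The resulting decrease of the variance at the unpinned sites cannot exceed the total decrease of $\chi$, and this inequality is Plefka's condition.

Assume that $\epsilon N\le K\le N/4$ and fix $0<\gamma\le1/4$. With the same $\alpha$, $k$, and $(\ell_r)$, let
\[
S=\{\ell_1,\ldots,\ell_k\},\qquad S^+=\{\ell_1,\ldots,\ell_{k+\lfloor\gamma N\rfloor}\}.
\]
A superscript $+$ marks the objects associated with $S^+$. The results of Sections \ref{sec:onsager} and \ref{sec:clt} apply to both states, with $n=0$ and $n=\lfloor\gamma N\rfloor$. Put
\[
\tau=V-V^+,\qquad\mathcal A=\frac1N\sum_{i\notin S^+}\Gamma_{ii}^2,\qquad\mathcal B=\frac1N\sum_{i\in S^+}\Gamma_{ii},
\]
and
\[
\eta_i=\xi_i-\xi_i^+=\theta_i^+-\theta_i-\tau\sigma_i.
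\]
In this section $\sigma$ is set equal to $\alpha$, as \eqref{resample} allows. Define
\[
U=\bigl(\alpha_I,\ m_I,\ \Gamma_{II},\ J_{II},\ \chi,\ \chi^+,\ \mathcal A,\ \mathcal B,\ \one_{I\notin S^+}\bigr).
\]
The vector $(U,\xi_I,\xi_I^+)$ is tight. In the next two lemmas we pass to an arbitrary subsequence along which it converges in law, and keep the same notation for the limit.

\subsection{The change of the local field}

\begin{lemma}\label{channel}
In the limit, $\tau\ge0$ and, conditionally on $U$, the variable $\eta_I$ is $N(0,\tau)$.
\end{lemma}

\begin{proof}
We first check that $\zeta=\chi^+$ is slow for the state associated with $S$. Since $\la\ds^+\ra^+=0$, formula \eqref{gibbsderiv} gives
\[
\nabla_i\chi^+=\bigl\la(\nu_0^+-\chi^+)\nabla_iH\bigr\ra^+.
\]
By \eqref{square} and \eqref{grad}, $\sum_i|\nabla_i\chi^+|^2\le C(\iota^+)^2N^2$. Slowness follows from Lemma \ref{pure}.

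Apart from $\alpha_I$ and $\chi^+$, the coordinates of $U$ are determined by $I$ and the state associated with $S$. Theorem \ref{clt} with $\zeta=\chi^+$ therefore shows that, in the limit, $\xi_I$ is $N(0,V-J_{II})$ conditionally on $U$.

The pair $(U,\eta_I)$ is a continuous function of $\alpha_I$ and of tight quantities determined by $I$ and the state associated with $S^+$. Theorem \ref{clt} for that state shows that, in the limit, $\xi_I^+$ is $N(0,V^+-J_{II})$ conditionally on $(U,\eta_I)$. Since $\xi_I=\eta_I+\xi_I^+$,
\[
e^{-(V-J_{II})t^2/2}=\E\bigl[e^{\ii t\eta_I}\,\big|\,U\bigr]\,e^{-(V^+-J_{II})t^2/2}.
\]
Thus the conditional characteristic function of $\eta_I$ is $e^{-\tau t^2/2}$, which also forces $\tau\ge0$.
\end{proof}

\begin{lemma}\label{gain}
In the limit, almost surely, $\mathcal B>0$ and
\begin{equation}\label{gaineq}
\chi-\chi^+\ge\mathcal B+\tau\mathcal A-\tau^2.
\end{equation}
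\end{lemma}

\begin{proof}
The $\lfloor\gamma N\rfloor$ additional sites are independent of $\Gamma$. Each site is hit with probability tending to $1-e^{-\gamma}$, and these events are negatively correlated. Also $\Gamma_{ii}=0$ for $i\in S$. Hence $\mathcal B=(1-e^{-\gamma})\chi\ge c(1-e^{-\gamma})$ in the limit.

For finite $N$, let $\hat m_i$ be the projection onto $[-1,1]$ of
\[
m_i+\Gamma_{ii}\bigl(\theta_i^+-\theta_i-\tau m_i\bigr)=m_i+\Gamma_{ii}\bigl(\eta_i+\tau(\alpha_i-m_i)\bigr).
\]
The left-hand side shows that $\hat m_i$ is determined by the state associated with $S^+$. Let $\Omega\ge0$ be a bounded continuous function of $(\chi,\chi^+,\mathcal A,\mathcal B)$; it is determined by the same state. The conditional mean minimizes the squared error, and $\Gamma_{ii}^+=0$ on $S^+$. Therefore
\[
\E[\Omega\chi^+]\le\E\bigl[\Omega\,\one_{I\notin S^+}(\alpha_I-\hat m_I)^2\bigr].
\]
The integrand on the right is a bounded continuous function of $(U,\eta_I)$, so we may pass to the limit. Removing the projection can only increase the error. Lemma \ref{channel} then gives
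\begin{equation}\label{mmse}
\lim\E[\Omega\chi^+]\le\lim\E\Bigl[\Omega\,\frac1N\sum_{i\notin S^+}\Bigl((1-\tau\Gamma_{ii})^2(\alpha_i-m_i)^2+\tau\Gamma_{ii}^2\Bigr)\Bigr].
\end{equation}
Here we have rewritten the expectation of a bounded continuous function of $U$ as a limit of finite $N$ expectations.

Expand $(1-\tau\Gamma_{ii})^2$ and apply \eqref{square} with $c_i=\one_{i\notin S^+}\Gamma_{ii}^p$ for $p=0,1,2$. Since $\Omega$ and $\tau$ are bounded, we may replace $(\alpha_i-m_i)^2$ by $\Gamma_{ii}$ in \eqref{mmse} at a cost of $C\E\iota\to0$. The normalized sum becomes
\[
\frac1N\sum_{i\notin S^+}\bigl(\Gamma_{ii}-\tau\Gamma_{ii}^2+\tau^2\Gamma_{ii}^3\bigr)\le\chi-\mathcal B-\tau\mathcal A+\tau^2.
\]
As $\Omega\ge0$ is arbitrary and $\tau=\cR(\chi)-\cR(\chi^+)$, this proves \eqref{gaineq}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:general}(ii) and \ref{thm:plefka}}

The first limit in Theorem \ref{thm:general}(ii) is part of Proposition \ref{onsager}. For the second, consider a subsequential limit as above. If $\chi^+\ge\chi$, then the monotonicity of $\cR$ and Lemma \ref{channel} force $\tau=0$, which contradicts Lemma \ref{gain}. Hence, almost surely,
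\[
\chi^+<\chi\le g_+\wedge1.
\]
Let $L$ be a Lipschitz constant of $\cR$, and let $w$ be a concave nondecreasing modulus of continuity of $\cR'$ on $[0,g_+\wedge1]$. Dividing \eqref{gaineq} by $\chi-\chi^+$ gives
\[
\mathcal A\,\frac{\cR(\chi)-\cR(\chi^+)}{\chi-\chi^+}\le1+L^2(\chi-\chi^+).
\]
Since $\mathcal A\le1$, it follows that
\begin{equation}\label{almost}
\mathcal A\,\cR'(\chi)-1\le w(\chi-\chi^+)+L^2(\chi-\chi^+).
\end{equation}

For finite $N$, the sequence $N^{-1}\E\tr\Gamma^{(r)}$ is nonincreasing in $r$ and takes values in $[0,1]$. Averaging over $k$ gives
\[
\E(\chi-\chi^+)\le\frac{\gamma N}K\le\frac\gamma\epsilon,
\]
and this bound passes to the limit. Also $N^{-1}\sum_i\Gamma_{ii}^2\le\mathcal A+\gamma$. Combining these facts with \eqref{almost} and Jensen's inequality, we obtain
\[
\limsup_{N\to\infty}\E\Bigl(\cR'(\chi\wedge g_+)\,\frac1N\sum_i\Gamma_{ii}^2-1\Bigr)_+\le w(\gamma/\epsilon)+L^2\gamma/\epsilon+L\gamma.
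\]
The left-hand side does not depend on $\gamma$. Letting $\gamma\downarrow0$ proves Theorem \ref{thm:general}(ii).

The sequence $K$ was arbitrary. Hence, for each fixed $\epsilon>0$, both limits hold uniformly over $\epsilon N\le K\le N/4$. By a diagonal argument, they hold uniformly over $\epsilon_NN\le K\le N/4$ for some $\epsilon_N\to0$, which we may take to be at least $N^{-1/2}$. For Ising spins, $\Gamma_{ii}=1-m_i^2$ and $\chi=1-q$. This proves Theorem \ref{thm:plefka}. \qed

\begin{appendices}

\section{Proof of Theorem \ref{thm:sets}}

We return to the model \eqref{ising}. Choose $\varepsilon_N\downarrow0$ so slowly that
\[
Q_N:=G^{\otimes2}\bigl(\sigma^1,\sigma^2\in A,\ R_{1,2}>q_N+\varepsilon_N\bigr)
\]
satisfies $\E Q_N\to0$. Then choose $K\to\infty$ with $K=o(N)$ and $2^K(\E Q_N)^{1/2}\to0$. Draw $\alpha$, $k$, and $(\ell_r)$ independently of $(A,q_N)$ given $O$, and let $\E'$ denote the average over these variables only.

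Let $p=\la\one_A\ra$, so that $\E'p=G(A)$. Let $Q$ be the probability, for two replicas from the state, of the event that defines $Q_N$. A cylinder of Gibbs weight $w$ has $wQ\le\min(w,Q_N/w)\le Q_N^{1/2}$. There are at most $2^K$ cylinders for each $S$, so $\E'Q\le2^KQ_N^{1/2}=o_P(1)$. By Lemma \ref{pure} and Theorem \ref{thm:tap}, also $\E'\iota=o_P(1)$ and $\E'\Delta(m)=o_P(1)$.

Define a probability average by $\widetilde\E F=\E'[pF]/G(A)$, and let $\bar m=\widetilde\E m$. By \eqref{linear},
\begin{equation}\label{setmean}
\|\la\one_A\sigma\ra-pm\|\le\iota.
\end{equation}
Since $\E'\la\one_A\sigma\ra=G(A)m^A$ and $1/G(A)$ is tight, we get $\|m^A-\bar m\|=o_P(1)$.

Next, \eqref{setmean} gives
\[
p^2\|m\|^2-2\iota\le\|\la\one_A\sigma\ra\|^2=\bigl\la\one_A(\sigma^1)\one_A(\sigma^2)R_{1,2}\bigr\ra\le p^2(q_N+\varepsilon_N)+Q.
\]
Since $\|m\|\le1$, it follows that $p\,(\|m\|^2-q_N-\varepsilon_N)_+\le(2\iota+Q)^{1/2}$. Therefore $\widetilde\E\|m\|^2\le q_N+o_P(1)$, and
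\[
\widetilde\E\|m-\bar m\|^2=\widetilde\E\|m\|^2-\|\bar m\|^2\le q_N-\|m^A\|^2+o_P(1).
\]
Finally, $\Delta$ is Lipschitz on $([-1,1]^N,\|\cdot\|)$, with a constant depending only on $\kappa$ and $\mu$. Hence
\[
\Delta(m^A)\le\widetilde\E\Delta(m)+C\,\widetilde\E\|m-\bar m\|+C\|m^A-\bar m\|\le C\bigl(q_N-\|m^A\|^2\bigr)_+^{1/2}+o_P(1),
\]
which completes the proof. \qed

\end{appendices}

\end{document}
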